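\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb,booktabs,fullpage}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\E}{\mathbb{E}}

\title{Online Vector Bin Packing for Every Bin Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
In online vector bin packing, vectors in $[0,1]^d$ arrive one at a time and must be packed into as few bins as possible, where a bin has size $B$ in every coordinate.
For integer $B$, Azar, Cohen, Kamara, and Shepherd (STOC 2013) showed that the exponent of $d$ in the optimal competitive ratio lies between $1/B$ and $1/(B-1)$.
We close this gap.
For every integer $B\ge2$, the optimal ratio is $\Theta(d^{1/B})$, with constants independent of both $d$ and $B$.
For every fixed real $B>1$, it is $\Theta(d^{1/\lceil B\rceil})$.
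The upper bounds are strict and come from a deterministic polynomial-time algorithm.
The lower bounds are asymptotic and apply to randomized algorithms.
We also determine the ratio up to a factor $O(\log^2 d)$ when a non-integer $B$ varies with $d$.
For the classical case $B=1$, we give a deterministic algorithm with asymptotic ratio at most $(d+1)/2+2\sqrt{2d}$.
For all $d\ge32$, this improves on the ratio $d+0.7$ of First Fit, which dates from 1976.
\end{abstract}

\section{Introduction}
This paper concerns the assignment of jobs that need several resources to as few servers as possible.
A small example shows the difficulty.
There are four resources and eight jobs.
The first two jobs each need half of a server's first resource, the next two each need half of its second resource, and so on.
Every job also needs $1\%$ of each other resource.
If each job goes to the first server with room, every server runs out of one resource and is of no further use (Table~\ref{tbl:ff}).
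If a server lets a job pass whenever it already holds a similar one, two servers suffice (Table~\ref{tbl:pass}).
We ask when a server should let a job pass, and how well the best rule can do.

\begin{table}[htb]
\begin{minipage}{.48\textwidth}
\centering
\caption{First server with room}\label{tbl:ff}
\tabcolsep=1.2mm
\begin{tabular}{c|cccccccc}
\toprule
Main resource&1&1&2&2&3&3&4&4\\\midrule
Server&A&A&B&B&C&C&D&D\\\bottomrule
\end{tabular}
\end{minipage}\hfill
\begin{minipage}{.48\textwidth}
\centering
\caption{Servers let similar jobs pass}\label{tbl:pass}
\tabcolsep=1.2mm
\begin{tabular}{c|cccccccc}
\toprule
Main resource&1&1&2&2&3&3&4&4\\\midrule
Server&A&B&A&B&A&B&A&B\\\bottomrule
\end{tabular}
\end{minipage}
\end{table}

Vector bin packing has been studied since the 1970s as a model of scheduling under resource constraints~\cite{GGJY,KM}.
Today it also serves as a model for placing virtual machines.
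The survey~\cite{CKPT} describes its history and applications.

We write $[n]=\{1,\dots,n\}$.
An input $\sigma$ is a sequence of nonzero vectors in $[0,1]^d$, called \emph{items}.
The \emph{load} of a bin is the sum of its items, and it must be at most $B$ in every coordinate.
The real number $B\ge1$ is the \emph{bin size}.
After rescaling, this is the same as having unit bins and entries at most $1/B$.
An online algorithm knows $d$ and $B$, and it must pack each item for good before it sees the next one.

The objective is to minimize the number of nonempty bins, and we compare algorithms by their strict and asymptotic competitive ratios (Section~\ref{sec:prelim}).
We address two questions.
The first is how the optimal ratio depends on $d$ when $B>1$.
Even for $B=2$, the known bounds were roughly $\sqrt d$ and $d$.
The second is whether any algorithm improves on First Fit when $B=1$.

\subsection{Related work}
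For $B=1$, Garey, Graham, Johnson, and Yao~\cite{GGJY} proved that First Fit has asymptotic competitive ratio $d+0.7$.
Balogh et al.~\cite{BCEL} record this as the best known upper bound for $d\ge2$, and we know of no later improvement.
Azar, Cohen, Kamara, and Shepherd~\cite{ACKS} derived a nearly linear lower bound on the strict ratio from the graph coloring bounds of Halld\'orsson and Szegedy~\cite{HS}.
Nearly linear bounds on the asymptotic ratio followed~\cite{BC,BCEL}, including $\Omega(d/\log^2d)$.

The closest work to ours is again~\cite{ACKS}, which also treats integer bin sizes $B\ge2$.
It proves a lower bound of $\Omega(d^{1/B-\varepsilon})$ and an upper bound of $d^{1/(B-1)}$ times polylogarithmic factors.
Its authors point out that the two exponents differ by a shift of one in $B$.
When $B$ is large compared with $\log d$, a ratio close to $e$ is attainable~\cite{ACFR}, and this is optimal for large $d$~\cite{ACR}.

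Our approach has parallels in the work of Kawase and Sumita~\cite{KS} on online max-min fair allocation.
They replace a uniformly random allocation by a deterministic rule whose loss does not depend on the number of items.
To do so, they classify values by powers of a fixed base and offer each item to the agents in turn, who pass according to what they have had before.
For i.i.d.\ inputs, they use a greedy rule with exponential discounts and analyze it against a randomized baseline.

We rely on several older ideas.
Exponential potentials are standard in derandomization~\cite{Rag} and online load balancing~\cite{AAFPW}, and they were applied to vector packing in~\cite{ACKS}.
Sums of products of entries were used for tail bounds by Schmidt, Siegel, and Srinivasan~\cite{SSS}.
The exponent $1/B$ is familiar from the offline rounding of packing integer programs~\cite{Sri}.

\subsection{Our results}
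Throughout, let $k=\lfloor B\rfloor$, $\gamma=B-k$, and
\[
\rho=\rho(d,B)=\min\bigl\{d^{1/k},\ (d/\gamma)^{1/(k+1)}\bigr\},
\]
where the second term is omitted if $\gamma=0$.
Table~\ref{tbl:summary} lists our bounds.

\begin{table}[ht]
\centering
\caption{Competitive ratios for online vector bin packing. The constants in our bounds are absolute. The notation $\tilde O$ hides polylogarithmic factors.}\label{tbl:summary}
\tabcolsep=1.5mm
\begin{tabular}{r|lll}
\toprule
&Earlier upper bound&Our upper bound&Our lower bound\\\midrule
Integer $B\ge2$&$\tilde O(d^{1/(B-1)})$ \cite{ACKS}&$O(d^{1/B})$ {\scriptsize(Thm.~\ref{thm:general})}&$\Omega(d^{1/B})$ {\scriptsize(Thm.~\ref{thm:integer})}\\
Non-integer $B$&as for $\lfloor B\rfloor$&$O(\rho)$ {\scriptsize(Thm.~\ref{thm:general})}&$\Omega(d^{1/\lceil B\rceil}+\rho/\log^2d)$ {\scriptsize(Thm.~\ref{thm:fractional})}\\
$B=1$&$d+0.7$ \cite{GGJY}&$d/2+O(\sqrt d)$ {\scriptsize(Thm.~\ref{thm:unit})}&--\\\bottomrule
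\end{tabular}
\end{table}

\subsubsection{Bins larger than the items}
Our main result is a deterministic, strictly $O(\rho)$-competitive algorithm (Theorem~\ref{thm:general}).
It imitates a uniformly random packing by a discounted greedy rule, with bins in the role that agents have in~\cite{KS}.
To guarantee room for every item, one would have to keep many bins below $B-1$ in all coordinates, which leads to the exponent $1/(B-1)$.
We give up this guarantee.
An item that fits in too few bins is set aside, and we show that the potential behind the greedy rule also bounds the number of such items.

The matching lower bound (Theorem~\ref{thm:integer}) uses geometrically spaced values.
An entry $1-\beta^n$ carries the integer $n$ as an address.
A later item can then use tiny entries to test whether earlier items have addresses in prescribed intervals.
This avoids the losses of a reduction from coloring.

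It follows that the optimal ratio is $\Theta(d^{1/\lceil B\rceil})$ for every fixed $B>1$.
For example, it is $\Theta(\sqrt d)$ whether the entries are limited to $50\%$ or to $99\%$ of a bin.
The function $\rho$ describes the transition between consecutive exponents up to a factor $O(\log^2d)$ (Theorem~\ref{thm:fractional}).

\subsubsection{Unit bins}
For $B=1$, we add a passing rule to First Fit.
A bin lets an item pass, even if it fits, when the item is too similar to the bin's contents.
We measure similarity by an inner product, whereas the passing rule in~\cite{KS} uses counters.
This rule packs all items with entries at most $1/2$ into $O(\sqrt d)\cdot\OPT$ bins.
Pairing the other items greedily gives the ratio $(d+1)/2+2\sqrt{2d}$ (Theorem~\ref{thm:unit}).

\medskip
Section~\ref{sec:prelim} gives the definitions.
Sections~\ref{sec:general} and~\ref{sec:unit} contain the algorithms, and Sections~\ref{sec:integer} and~\ref{sec:fractional} contain the lower bounds.
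Section~\ref{sec:conclusion} states what we leave open.

\section{Preliminaries}\label{sec:prelim}
Let $\ALG(\sigma)$ and $\OPT(\sigma)$ be the numbers of bins used by an online algorithm and by an optimal offline packing.
For fixed $d$ and $B$, the \emph{strict} and \emph{asymptotic competitive ratios} are
\[
\sup_\sigma\frac{\E[\ALG(\sigma)]}{\OPT(\sigma)}
\qquad\text{and}\qquad
\limsup_{\OPT(\sigma)\to\infty}\frac{\E[\ALG(\sigma)]}{\OPT(\sigma)}.
\]
Here $\sigma$ is nonempty and does not depend on the algorithm's random choices.
Both ratios are at least $1$, and the strict ratio is at least the asymptotic one.
We omit $\sigma$ when it is clear.

Let $L(\sigma)=\max_{j\in[d]}\sum_{v\in\sigma}v_j$.
Clearly,
\begin{equation}\label{eq:load}
L(\sigma)\le B\cdot\OPT(\sigma).
\end{equation}
Our lower bounds use random inputs.
If an algorithm uses at least $a$ bins in expectation on a random input with finite support, then it does so on some fixed input in the support.
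A construction with fewer than $d$ coordinates is padded with zeros.

\section{Algorithm for General Bin Sizes}\label{sec:general}
Let $\lambda=\lceil11\rho\rceil$.
The algorithm maintains the least $T\in\{1,2,4,\dots\}$ such that the items seen so far, including the current one, satisfy $L\le BT$.
A \emph{phase} is a maximal run of items with the same $T$.
Each phase has its own $q=2\lambda T$ \emph{shared} bins.
There is also one sequence of \emph{reserve} bins, common to all phases.
A reserve bin takes any $k$ items, which always fit.

The randomized rule that we imitate is the following.
If the item fits in at least half of the shared bins, choose one of those uniformly at random.
Otherwise use a reserve bin.
To derandomize it, we give coordinate $j$ of a shared bin $b$ the weight
\[
W_{bj}=\prod_{v\in b}(1+\lambda v_j),
\]
and we discount this weight by a factor $Z_j$ that bounds its expected growth under the randomized rule.
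Algorithm~\ref{alg:general} gives the details.
For rational inputs it runs in polynomial time, since $\lambda\le12d$ and $T$ is at most twice the number of items.

\begin{algorithm}[htb]
\caption{Strictly $O(\rho)$-competitive deterministic algorithm}\label{alg:general}
\ForEach{item $v$}{
Update $T$\;
\If{a new phase begins}{
Take $q=2\lambda T$ empty shared bins, and set $W_{bj}\gets1$ and $Z_j\gets1$ for all $b,j$\;
}
Let $F$ be the set of shared bins of this phase in which $v$ fits\;
\eIf{$|F|<q/2$}{
Put $v$ in a reserve bin with fewer than $k$ items, opening one only if necessary\;
}{
$Z_j\gets Z_j(1+v_j/T)$ for all $j$\;
Put $v$ in a bin $b\in F$ that minimizes $\sum_jv_jW_{bj}/Z_j$\;
$W_{bj}\gets W_{bj}(1+\lambda v_j)$ for all $j$\;
}
}
\end{algorithm}

\begin{theorem}\label{thm:general}
For every $d\ge1$, every real $B\ge1$, and every input, Algorithm~\ref{alg:general} uses at most $192\,\rho(d,B)\cdot\OPT$ bins.
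\end{theorem}

The proof rests on three lemmas.
The first says that an overloaded coordinate has large weight.
Put $H=4de^B$.

\begin{lemma}\label{lem:product}
If $x_1,\dots,x_n\in[0,1]$ and $\sum_ix_i\ge B$, then $\prod_i(1+\lambda x_i)\ge H$.
\end{lemma}
\begin{proof}
Decrease the numbers until their sum is exactly $B$.
While two of them satisfy $0<x\le y<1$, move mass from $x$ to $y$ until $x=0$ or $y=1$.
This preserves $x+y$ and does not increase $xy$, so it does not increase $(1+\lambda x)(1+\lambda y)$.
At the end, at most one number is fractional.
Hence the original product is at least $(1+\lambda)^k(1+\gamma\lambda)$.

Note that $11>4e$.
If $\rho=d^{1/k}$, then $(1+\lambda)^k\ge11^kd\ge4e^kd$ and $1+\gamma\lambda\ge1+2\gamma\ge e^\gamma$.
If $\rho=(d/\gamma)^{1/(k+1)}$, then $(1+\lambda)^k(1+\gamma\lambda)\ge\gamma\lambda^{k+1}\ge11^{k+1}d\ge4e^{k+1}d$.
In both cases the product is at least $H$.
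\qed\end{proof}

Fix a phase and write $W_j=\sum_bW_{bj}$, where the sum ranges over its shared bins.
The items of the phase sum to at most $BT$ in each coordinate.

\begin{lemma}\label{lem:potential}
At the start of the phase and after each of its items, $\sum_jW_j\le qH/4$.
\end{lemma}
\begin{proof}
Let $\Phi=\sum_jW_j/Z_j$, which is initially $dq$.
An item sent to a reserve bin does not change $\Phi$.
Suppose that $v$ goes to a shared bin, and let $Z'_j=Z_j(1+v_j/T)$.
Putting $v$ in $b$ changes the potential to
\[
\sum_j\frac{W_j+\lambda v_jW_{bj}}{Z'_j}.
\]
The algorithm minimizes this expression over $b\in F$, so the new potential is at most its average over $F$.
Since $|F|\ge\lambda T$ and $\sum_{b\in F}W_{bj}\le W_j$, the average is at most
\[
\sum_j\frac{W_j(1+v_j/T)}{Z'_j}=\Phi.
\]
Thus $\Phi\le dq$ throughout.
As $1+x\le e^x$, we also have $Z_j\le e^{BT/T}=e^B$.
Therefore $\sum_jW_j\le e^Bdq=qH/4$.
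\qed\end{proof}

\begin{lemma}\label{lem:reserve}
At most $\lambda BT$ items of the phase go to reserve bins.
\end{lemma}
\begin{proof}
Let $R$ be the set of these items, and consider the arrival of $v\in R$.
For each shared bin $b\notin F$, adding $v$ would overload some coordinate $j$.
Lemma~\ref{lem:product} then gives $W_{bj}(1+\lambda v_j)\ge H$.
There are more than $q/2$ such bins, so $\sum_jW_j(1+\lambda v_j)\ge qH/2$.
By Lemma~\ref{lem:potential},
\begin{equation}\label{eq:reserve}
\lambda\sum_jW_jv_j\ge qH/4.
\end{equation}
Weights never decrease during the phase, so \eqref{eq:reserve} remains true when $W_j$ is replaced by its final value $W_j^*$.
Summing over $R$ and using Lemma~\ref{lem:potential} once more, we get
\[
|R|\cdot\frac{qH}4\le\lambda\sum_jW_j^*\sum_{v\in R}v_j\le\lambda BT\sum_jW_j^*\le\lambda BT\cdot\frac{qH}4.
\]
\qed\end{proof}

\begin{proof}[of Theorem~\ref{thm:general}]
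Let $T^*$ be the last value of $T$.
Either $T^*=1$, or $BT^*/2<L\le B\cdot\OPT$ by \eqref{eq:load}.
In both cases $T^*\le2\,\OPT$.
The sum $U$ of the values of $T$ over all phases therefore satisfies $U\le4\,\OPT$.

There are $2\lambda U$ shared bins.
By Lemma~\ref{lem:reserve}, at most $\lambda BU\le2k\lambda U$ items go to reserve bins, and they occupy at most $2\lambda U$ bins.
As $\lambda\le12\rho$, the total is at most $4\lambda U\le192\rho\cdot\OPT$.
\qed\end{proof}

\begin{remark}
For items in $\{0,1\}^d$ and integer $B$, the bin sizes $B$ and $B+1/2$ allow the same packings.
Theorem~\ref{thm:general} thus gives the ratio $O(d^{1/(B+1)})$ for such items.
\end{remark}

\section{Algorithm for Unit Bins}\label{sec:unit}
Now let $B=1$.
Call an item \emph{heavy} if some entry exceeds $1/2$, and \emph{light} otherwise.
We pack the two kinds in separate bins.
After doubling, the light items form an instance with bin size $2$, so Theorem~\ref{thm:general} already packs them into $O(\sqrt d)\cdot\OPT$ bins.
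The passing rule below is simpler and has a much smaller constant.

The \emph{volume} of an item $v$ is $\|v\|_1$.
For a bin $b$ of light items, let $\ell_b$ be its load, let $s_b=\|\ell_b\|_1$, and let $f_b$ be the volume of its first item.
Fix a parameter $V>0$.
The bin \emph{accepts} an item $v$ if
\begin{align}
\langle\ell_b,v\rangle&\le\|v\|_1/(4V),\label{eq:similar}\\
s_b-f_b+\|v\|_1&\le V,\label{eq:volume}
\end{align}
and it \emph{passes} otherwise.
Condition \eqref{eq:similar} keeps similar items apart.
Condition \eqref{eq:volume} limits the volume added after the first item.

\begin{algorithm}[htb]
\caption{Deterministic algorithm with ratio $d/2+O(\sqrt d)$ for $B=1$}\label{alg:unit}
\ForEach{item $v$}{
\eIf{$v$ is heavy}{
Put $v$ in a bin that holds exactly one heavy item and has room for $v$, or in a new bin if there is none\;
}{
Offer $v$ to the bins of light items in the order in which they were opened\;
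Put $v$ in the first bin that accepts it, or in a new bin if all of them pass\;
}
}
\end{algorithm}

\begin{theorem}\label{thm:unit}
Let $B=1$, $d\ge8$, and $V=\sqrt{d/8}$.
Algorithm~\ref{alg:unit} produces a feasible packing with at most
\[
\Bigl(\frac{d+1}2+2\sqrt{2d}\Bigr)\cdot\OPT+1
\]
bins.
For $d\ge32$, the coefficient is at most $d+1/2$.
\end{theorem}

The rule for light items never tests whether an item fits, so we check this first.

\begin{lemma}\label{lem:feasible}
For every $V>0$, no bin of light items is overloaded.
\end{lemma}
\begin{proof}
Let $v^1,\dots,v^n$ be the items of a bin in order of arrival.
By \eqref{eq:similar} and \eqref{eq:volume},
\[
\sum_j\sum_{a<c}v^a_jv^c_j=\sum_{c=2}^n\Bigl\langle\sum_{a<c}v^a,\,v^c\Bigr\rangle\le\frac1{4V}\sum_{c=2}^n\|v^c\|_1\le\frac14.
\]
Suppose that coordinate $j$ has load $y>1$.
All entries are at most $1/2$, so this coordinate alone contributes
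\[
\sum_{a<c}v^a_jv^c_j=\frac12\Bigl(y^2-\sum_a(v^a_j)^2\Bigr)\ge\frac12\Bigl(y^2-\frac y2\Bigr)>\frac14,
\]
a contradiction.
\qed\end{proof}

\begin{lemma}\label{lem:count}
Let $S$ be the total volume of the light items.
They occupy at most $S/V+\lceil4VL\rceil$ bins, where $L=L(\sigma)$.
\end{lemma}
\begin{proof}
When a light item $v$ arrives, $\sum_b\langle\ell_b,v\rangle\le L\|v\|_1$.
Hence fewer than $4VL$ bins violate \eqref{eq:similar}.
We can therefore color the bins greedily, in order of opening, with at most $\lceil4VL\rceil$ colors so that the following holds.
No bin has the same color as an earlier bin that violated \eqref{eq:similar} when the later bin's first item arrived.

Let $b_1,\dots,b_r$ be the bins of one color in order of opening.
For $a<r$, the bin $b_a$ passed on the first item of $b_{a+1}$, so it violated \eqref{eq:volume}.
Volumes only grow, and thus the final volumes satisfy $s_{b_a}>V+f_{b_a}-f_{b_{a+1}}$.
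Adding these inequalities and $s_{b_r}\ge f_{b_r}$ gives $\sum_{a=1}^rs_{b_a}\ge(r-1)V$.
The lemma follows by summing over the colors.
\qed\end{proof}

\begin{proof}[of Theorem~\ref{thm:unit}]
The packing is feasible by Lemma~\ref{lem:feasible}.
Let $h$ be the number of heavy items.
A feasible bin has at most one entry above $1/2$ in each coordinate, so $h\le d\cdot\OPT$.
No two heavy items that end up alone fit together, since the later one would not have opened a bin.
There are thus at most $\OPT$ of them, and the heavy items occupy at most $(h+\OPT)/2$ bins.

The total volume of all items is at most $d\cdot\OPT$, so $S\le d\cdot\OPT-h/2$.
By Lemma~\ref{lem:count} and \eqref{eq:load},
\[
\ALG\le\frac{h+\OPT}2+\frac{d\cdot\OPT-h/2}V+4V\cdot\OPT+1.
\]
Since $V\ge1$, the right-hand side is nondecreasing in $h$.
Substituting $h=d\cdot\OPT$ and $d/(2V)=4V=\sqrt{2d}$ gives the bound.
Finally, $2\sqrt{2d}\le d/2$ for $d\ge32$.
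\qed\end{proof}

\begin{remark}
For $B=2$, halve all entries and take $V=\sqrt d/2$.
Lemmas~\ref{lem:feasible} and~\ref{lem:count} then give a packing with at most $4\sqrt d\cdot\OPT+1$ bins.
\end{remark}

\section{Impossibility for Integer Bin Sizes}\label{sec:integer}
We next show that Theorem~\ref{thm:general} is tight for integer bin sizes.

\begin{theorem}\label{thm:integer}
For all integers $B\ge2$ and $d\ge1$, every randomized algorithm has asymptotic competitive ratio at least $d^{1/B}/17$.
\end{theorem}

The claim is trivial if $d^{1/B}<2e$.
Otherwise let $D=\lfloor Bd^{1/B}/(2e)\rfloor$, so that $D\ge B$.
The input will have $D$ rounds.
An optimal bin will hold one item from each round, while most items of an online packing will lie in bins with at most $B+1$ items.
As in~\cite{ACKS,BCEL}, a later item excludes earlier ones through a tiny entry in a nearly full coordinate.
Values separated by large ratios also occur in the adaptive constructions of~\cite{BCEL}.

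\paragraph{Labels and homes.}
Let $M$ be a large integer and $N=M^D$.
A \emph{label} is a word $x\in\{0,\dots,M-1\}^D$, and $n(x)\in[N]$ is its rank in lexicographic order.
Round $t\in[D]$ presents one item $(t,x)$ for each label $x$, in this order.

Choose $r_1,\dots,r_D$ independently and uniformly from $\{0,\dots,M-1\}$.
The \emph{home} of $(t,x)$ is the word obtained from $x$ by subtracting $r_t$ from its $t$th digit modulo $M$.
Each word is the home of exactly one item in every round.

For $i<t$, let $J_i(t,x)$ be the set of labels $y$ such that the home of $(i,y)$ begins with $x_1,\dots,x_{t-1}$.
These are the labels that begin with $x_1,\dots,x_i+r_i,\dots,x_{t-1}$, where the addition is modulo $M$.
They form a nonempty interval in lexicographic order.

\paragraph{Vectors.}
There is one coordinate $(I,s)$ for each set $I\subseteq[D]$ of size $B$ and each map $s\colon I\to\{+,-\}$.
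The number of coordinates is $2^B\binom DB\le(2eD/B)^B\le d$.
Let $\beta=1/(2D)$, and define
\[
\delta^+(x)=\beta^{n(x)},\qquad
\delta^-(x)=\beta^{N+1-n(x)},\qquad
\mu_i^\pm(t,x)=\min_{y\in J_i(t,x)}\delta^\pm(y).
\]
The entry of item $(t,x)$ in coordinate $(I,s)$ is
\[
\begin{cases}
1-\delta^{s(t)}(x)&\text{if }t\in I,\\
\frac1D\sum_{i\in I}\mu_i^{s(i)}(t,x)&\text{if }t>\max I,\\
0&\text{otherwise.}
\end{cases}
\]
All entries lie in $[0,1]$.
The vectors of the first $t$ rounds depend only on $r_1,\dots,r_{t-1}$.

\begin{lemma}\label{lem:gadget}
For every choice of $r_1,\dots,r_D$, the following statements hold.
\begin{enumerate}
\item[(a)] The $D$ items with a common home fit in one bin.
\item[(b)] In a feasible bin with more than $B$ items, all items come from different rounds.
\item[(c)] Let $I\subseteq[t-1]$ have size $B$. If a bin contains, for each $i\in I$, an item $(i,y^i)$ with $y^i\notin J_i(t,x)$, then $(t,x)$ does not fit in it.
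\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let the items be $(t,x^t)$ for $t\in[D]$.
Their home agrees with $x^t$ in the first $t-1$ digits, so $x^i\in J_i(t,x^t)$ for all $i<t$.
Fix $(I,s)$ and let $\Delta=\sum_{i\in I}\delta^{s(i)}(x^i)$.
The rounds in $I$ contribute $B-\Delta$ to this coordinate.
Each other round contributes at most $\Delta/D$.
The load is therefore at most $B$.

(b) Otherwise some $B+1$ items of the bin come from at most $B$ rounds.
Take a set $I$ of size $B$ that contains these rounds.
Every coordinate $(I,s)$ has load at least $(B+1)(1-\beta)$, which exceeds $B$ because $\beta<1/(B+1)$.

(c) Set $s(i)=+$ if $y^i$ comes after the interval $J_i(t,x)$, and $s(i)=-$ if it comes before.
In both cases $\delta^{s(i)}(y^i)\le\beta\mu_i^{s(i)}(t,x)$.
With $(t,x)$ added, the load in coordinate $(I,s)$ would be at least
\[
B+\Bigl(\frac1D-\beta\Bigr)\sum_{i\in I}\mu_i^{s(i)}(t,x)>B.
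\]
\qed\end{proof}

\begin{proof}[of Theorem~\ref{thm:integer}]
By Lemma~\ref{lem:gadget}(b), a feasible bin has at most $D$ items.
Together with (a), this gives $\OPT=N$.

Fix an algorithm.
Call an item of round $t$ \emph{lucky} if the bin it enters holds at most $B$ items beforehand, and one of these is from an earlier round and has a home with the same $t$th digit as its own home.
Condition on the algorithm's random choices and on $r_1,\dots,r_{t-1}$.
This fixes the packing of the first $t$ rounds and the homes of the items of the first $t-1$ rounds.
The $t$th digit of the home of $(t,x)$ is still uniform.
Hence each item is lucky with probability at most $B/M$.

We claim that every bin with at least $B+2$ items contains a lucky item.
Its items come from different rounds by (b).
Let $(t,x)$ be its $(B+2)$nd item, and suppose that none of the first $B+1$ items is lucky.
Then the homes of any two of these differ in the digit indexed by the later one's round, and this index is less than $t$.
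So at most one of the $B+1$ homes begins with $x_1,\dots,x_{t-1}$.
At least $B$ of the items therefore satisfy the hypothesis of (c), and $(t,x)$ does not fit.
This contradiction proves the claim.

The expected number of lucky items is at most $DN\cdot B/M$.
By the claim, the expected number of items in bins with at least $B+2$ items is at most $D$ times this.
All other bins hold at most $B+1$ items, and thus
\[
\E[\ALG]\ge\frac{DN}{B+1}\Bigl(1-\frac{DB}M\Bigr).
\]
As $M\to\infty$, we have $\OPT=N\to\infty$.
The asymptotic ratio is therefore at least
\[
\frac D{B+1}\ge\frac B{B+1}\cdot\frac{d^{1/B}}{4e}\ge\frac{d^{1/B}}{6e}\ge\frac{d^{1/B}}{17}.
\]
\qed\end{proof}

\section{Impossibilities for Non-integer Bin Sizes}\label{sec:fractional}
We give two bounds for non-integer $B$.
The first matches Theorem~\ref{thm:general} when $B$ is fixed.
The second shows that the dependence on $\gamma$ is needed.
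It adapts the random color lists of Halld\'orsson and Szegedy~\cite{HS}, with items repeated as in~\cite{BC,BCEL}.

\begin{theorem}\label{thm:fractional}
Let $B>1$ be a non-integer and let $d\ge2$.
The asymptotic competitive ratio of every randomized algorithm is at least $d^{1/\lceil B\rceil}/17$.
It is also $\Omega(\rho(d,B)/\log^2d)$, with an absolute constant.
\end{theorem}
\begin{proof}
For the first bound, take the inputs of Theorem~\ref{thm:integer} for bin size $\lceil B\rceil$ and multiply all entries by $B/\lceil B\rceil$.
The feasible packings stay the same.

For the second bound, we may assume $\rho\ge4e$, which implies $k\le\ln d$.
Let
\[
D=\lfloor k\rho/(4e)\rfloor\ge k,\qquad
g=\min\{1,2\gamma\}>\gamma,\qquad
\nu=8k+\lceil32\ln(2kD)\rceil=O(\log d).
\]
Partition $[D]$ into as few blocks of size at most $\lfloor1/g\rfloor$ as possible.
Since $\lfloor1/g\rfloor\ge1/(4\gamma)$, there are at most $1+4\gamma D$ blocks.
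We use one coordinate $(I,G)$ for each set $I\subseteq[D]$ of size $k$ and each block $G$.
As $\rho^k\le d$ and $\gamma\rho^{k+1}\le d$, the number of coordinates is at most
\[
(\rho/4)^k(1+\gamma k\rho/e)\le4^{-k}(1+k/e)\,d\le d.
\]

There are $2\nu$ colors, grouped into $\nu$ pairs.
Independently for each $t\in[D]$, form a list $Y_t$ by choosing one color from each pair, independently and uniformly.
Then choose $c_t$ uniformly from $Y_t$.
Round $t$ consists of $N$ identical items, which are said to have color $c_t$.
Their entry in coordinate $(I,G)$ is $1$ if $t\in I$.
It is $g$ if $t\in G$, $t>\max I$, and $c_i\notin Y_t$ for all $i\in I$.
Otherwise it is $0$.
These vectors depend only on $Y_t$ and $c_1,\dots,c_{t-1}$.

Consider a bin with one item from each round of a given color $c$, and a coordinate $(I,G)$.
If some round of $I$ has color $c$, the second rule applies to no item in the bin, because $c$ belongs to all of their lists.
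The load is then at most $k$.
Otherwise it is at most $g|G|\le1$.
The bin is therefore feasible, and $N/B\le\OPT\le2\nu N$.

Now fix an algorithm.
A bin takes at most $k$ items from any one round.
Call it \emph{rich} in round $t$ if it contains at least $\nu/2$ colors before that round.
Condition on the first $t-1$ rounds, including their colors and their packing.
For a rich bin, the number of its colors outside $Y_t$ is a sum of independent $\{0,1\}$-valued variables, one for each pair, with mean at least $\nu/4$.
Since $k\le\nu/8$, the Chernoff bound shows that this number is less than $k$ with probability at most $e^{-\nu/32}\le1/(2kD)$.
If the number is at least $k$, an item of round $t$ would raise some load in the bin to at least $k+g>B$.
There are at most $DN$ rich bins.
In expectation, they therefore receive at most $DN\cdot k/(2kD)=N/2$ items of round $t$.

Consider the pairs $(b,t)$ such that bin $b$ is not rich in round $t$ and receives an item of that round.
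Their expected number is at least $DN/(2k)$.
Given the past, $Y_t$, and the packing of round $t$, the color $c_t$ is uniform among $\nu$ colors.
It is thus new to such a bin with probability at least $1/2$.
Each bin gains at most $\nu$ colors in this way, so $\nu\,\E[\ALG]\ge DN/(4k)$.
Letting $N\to\infty$, we conclude that the asymptotic ratio is at least
\[
\frac D{8k\nu^2}\ge\frac\rho{64e\nu^2}=\Omega\Bigl(\frac\rho{\log^2d}\Bigr).
\]
\qed\end{proof}

\section{Concluding remarks}\label{sec:conclusion}
For every fixed bin size $B>1$, the optimal competitive ratio of online vector bin packing is $\Theta(d^{1/\lceil B\rceil})$.
This order is the same for deterministic and randomized algorithms, and for the strict and asymptotic ratios.
For unit bins, letting bins pass on items halves the leading term of the First Fit bound.

We leave three questions open.
For $B=1$, we have not determined the best coefficient of $d$, and Theorem~\ref{thm:unit} does not improve on First Fit when $d<32$.
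For $B$ slightly above an integer, our bounds can differ by a factor $O(\log^2d)$.
Finally, the inputs of Section~\ref{sec:integer} need very high precision, and it would be useful to know whether the same bound holds for entries with $O(\log d)$ bits.

\begin{thebibliography}{99}
\bibitem{AAFPW}
Aspnes, J., Azar, Y., Fiat, A., Plotkin, S., Waarts, O.: On-line routing of virtual circuits with applications to load balancing and machine scheduling. J. ACM 44 (1997)

\bibitem{ACFR}
Azar, Y., Cohen, I.R., Fiat, A., Roytman, A.: Packing small vectors. In: SODA (2016)

\bibitem{ACKS}
Azar, Y., Cohen, I.R., Kamara, S., Shepherd, F.B.: Tight bounds for online vector bin packing. In: STOC (2013)

\bibitem{ACR}
Azar, Y., Cohen, I.R., Roytman, A.: Online lower bounds via duality. In: SODA (2017). arXiv:1604.01697

\bibitem{BCEL}
Balogh, J., Cohen, I.R., Epstein, L., Levin, A.: Truly asymptotic lower bounds for online vector bin packing. In: APPROX/RANDOM (2021). Earlier version by Balogh, Epstein, and Levin: arXiv:2008.00811

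\bibitem{BC}
Bansal, N., Cohen, I.R.: An asymptotic lower bound for online vector bin packing. arXiv:2007.15709 (2020)

\bibitem{CKPT}
Christensen, H.I., Khan, A., Pokutta, S., Tetali, P.: Approximation and online algorithms for multidimensional bin packing: A survey. Computer Science Review 24, 63--79 (2017)

\bibitem{GGJY}
Garey, M.R., Graham, R.L., Johnson, D.S., Yao, A.C.: Resource constrained scheduling as generalized bin packing. J. Combin. Theory Ser. A 21 (1976)

\bibitem{HS}
Halld\'orsson, M.M., Szegedy, M.: Lower bounds for on-line graph coloring. Theoret. Comput. Sci. 130 (1994)

\bibitem{KS}
Kawase, Y., Sumita, H.: Online max-min fair allocation. arXiv preprint (November 2021)

\bibitem{KM}
Kou, L.T., Markowsky, G.: Multidimensional bin packing algorithms. IBM J. Res. Dev. 21 (1977)

\bibitem{Rag}
Raghavan, P.: Probabilistic construction of deterministic algorithms: Approximating packing integer programs. J. Comput. Syst. Sci. 37 (1988)

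\bibitem{SSS}
Schmidt, J.P., Siegel, A., Srinivasan, A.: Chernoff--Hoeffding bounds for applications with limited independence. SIAM J. Discrete Math. 8 (1995)

\bibitem{Sri}
Srinivasan, A.: Improved approximation guarantees for packing and covering integer programs. SIAM J. Comput. 29 (1999)
\end{thebibliography}
\end{document}
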